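# Finite-dimensional symplectic cohomology and the geography of wrapped Floer algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Weinstein structures on $\mathbb R^{2n}$ whose rational symplectic cohomology has dimension 16. They contain a Lagrangian plane whose rational wrapped Floer cohomology has dimension 1. In characteristic zero, this answers negatively the two folk questions of whether these groups must be zero or infinite-dimensional. More generally, we determine exactly which dg algebras over $\mathbb Q$ are wrapped Floer algebras of Lagrangians in Weinstein manifolds. The main tool is a realization theorem: every Calabi–Yau completion, of large dimension, of a finite cell dg algebra is the wrapped Fukaya category of a subdomain of an affine Fermat quartic.

## 1. Introduction

Ganatra [Ga2, §1] records two old questions.

**Question 1.** Must the symplectic cohomology $SH^*(X)$ of a non-compact Liouville manifold be zero or infinite-dimensional?

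**Question 2.** Let $L\subset X$ be a connected non-compact exact Lagrangian with Legendrian ends. Must $HW^*(L,L)$ be zero or infinite-dimensional?

Positive answers would imply the Weinstein conjecture for $\partial_\infty X$ and the chord conjecture for $\partial_\infty L$.

**Previous results.** The best general result is Ganatra's theorem [Ga2]. For Weinstein $X$ of positive dimension, the wrapped Fukaya category is zero or non-proper, and each such $L$ is zero or a non-proper object. Lazarev and Sylvan [LS] proved a form of the dichotomy in Question 2 for $T^*S^n$.

Finite non-zero symplectic cohomology was known for non-exact manifolds [Ri, RS] and with twisted coefficients [BR]. Smooth Calabi–Yau algebras with finite-dimensional Hochschild cohomology, such as Weyl algebras, are pointed out in [Ga2]; see also [HSW] for a related algebraic counterexample. To my knowledge, both questions were open in the exact, untwisted setting. Question 1 is also listed as open in [CHK].

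**Theorem A.** *For every sufficiently large $n$ there are a Weinstein manifold $X$ diffeomorphic to $\mathbb R^{2n}$ and a Lagrangian plane $L\subset X$, conical at infinity, such that over every field $\mathbb K$ of characteristic zero*
$$\sum_i \dim SH^i(X)\,q^i=(1+q)^3+2q^{n-6}(1+q)^2,\qquad HW^*(L,L)=\mathbb K .$$

So both questions have negative answers. Moreover, the unital acceleration map $H^*(L)\to HW^*(L,L)$ is an isomorphism. Thus the open-string analogue of the algebraic Weinstein conjecture fails in characteristic zero.

From now on the ground field is $\mathbb Q$. We write $\mathcal W(X)$ for the split-closed pretriangulated wrapped Fukaya category. A dg algebra is *finite cell* if it is quasi-isomorphic to some $\mathbb Q\langle x_1,\dots,x_r\rangle$ with $dx_i\in\mathbb Q\langle x_1,\dots,x_{i-1}\rangle$. It is of *finite type* if it is a homotopy retract of a finite cell algebra.

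Theorem A is the case $C=E_1=\mathbb Q$ of the following.

**Theorem B.** *Let $C$ be a dg algebra of finite type and let $E_1,\dots,E_r\in\operatorname{Perf}C$. For every sufficiently large $n$ there are a Weinstein manifold $X$ diffeomorphic to $\mathbb R^{2n}$ and a fully faithful functor*
$$\operatorname{Perf}C\hookrightarrow\mathcal W(X)$$
*which sends each $E_i$ to a graded Lagrangian cocore plane. As graded vector spaces,*
$$SH^*(X)\cong \big(HH^*(C)\otimes H^*(T^3)\big)\ \oplus\ \big(HH_{-*}(C)\otimes H^*(T^2)\big)^{\oplus2}[6-n].$$

**Corollary C.** *For a dg algebra $D$ over $\mathbb Q$, the following are equivalent.*

1. *$D$ is quasi-isomorphic to the endomorphism algebra of a perfect module over a dg algebra of finite type.*
2. *$D\simeq CW^*(L,L)$ for a $\mathbb Z$-graded exact Lagrangian brane $L$ in some Weinstein manifold.*
3. *For every large $n$, $D\simeq CW^*(L,L)$ for a Lagrangian plane $L$ in a Weinstein manifold diffeomorphic to $\mathbb R^{2n}$.*

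*In particular, every finite-dimensional associative $\mathbb Q$-algebra is the wrapped Floer cohomology of a Lagrangian plane.*

The geometric input is a realization theorem. For a smooth dg algebra $B$, let $B^!=\operatorname{Hom}_{B^e}(B,B^e)$ be the inverse dualizing bimodule. Keller's Calabi–Yau completion [Ke] is the tensor algebra
$$\Pi_n(B)=T_B(B^![n-1]).$$

**Theorem D.** *Let $B$ be a finite cell dg algebra and let $E_1,\dots,E_r$ be finite twisted complexes of free $B$-modules. For every sufficiently large $n$ there is a Weinstein manifold $X$, obtained from*
$$V=\{z_0^4+\dots+z_n^4=1\}\subset\mathbb C^{n+1}$$
*by deleting finitely many cocore planes, such that $\mathcal W(X)\simeq\operatorname{Perf}\Pi_n(B)$. Each $E_i\otimes_B\Pi_n(B)$ corresponds to a graded cocore of $X$.*

Earlier realizations of Calabi–Yau completions concern special algebras, such as path algebras of quivers [LU, KaL]. Deleting Lagrangian disks was used in [LS], following [AS], to invert primes. Theorem D shows that this operation can impose arbitrary relations.

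**Outline.** Section 3 encodes any finite cell algebra by a cubical diagram in which specified faces are required to be acyclic. Section 4 matches the faces of a cube with critical handles of $V$, so that deleting handles imposes acyclicity. Section 5 constructs an algebra, modelled on Inoue surfaces [In], for which the higher tensor powers of the inverse dualizing bimodule have no Hochschild homology. Section 6 combines these.

**What is not proved.** The construction needs characteristic zero, and I make no claim about Questions 1 and 2 over finite fields. I do not estimate how large $n$ must be. The map $H^*(X)\to SH^*(X)$ is not an isomorphism in Theorem A. No counterexample to the Weinstein conjecture or the chord conjecture is claimed.

## 2. Conventions and quoted results

### Algebra

Gradings are cohomological. All Homs, tensor products, limits and colimits are derived. A *stable category* means a $\mathbb Q$-linear stable $\infty$-category, or equivalently a pretriangulated dg category.

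We write $\operatorname{Perf}B$ for perfect right modules and $B\text{-Mod}$ for all left modules. The subcategory $\operatorname{Fin}B\subset\operatorname{Perf}B$ is generated by $B$ under shifts and cones only. For a bimodule $M$, put $HH(B,M)=B\otimes_{B^e}M$ and $HH(B)=HH(B,B)$. If $B$ is smooth, then $HH(B,B^!)$ computes $HH^*(B)$.

**(A1)** Finite type is Morita invariant, is preserved by tensor products, and implies smoothness. Smooth proper dg algebras are of finite type. See [TV, §2].

**(A2)** Let $\mathcal A\subset\mathcal B$ be a dense triangulated subcategory. Then $K_0(\mathcal A)\to K_0(\mathcal B)$ is injective, and $\mathcal A$ consists of the objects whose class lies in the image [Th, §2].

### Floer theory

All Weinstein manifolds have finitely many handles. Let $\dim X=2n$.

**(F1)** $SH^*(X)\cong HH_{n-*}(\mathcal W(X))$ for Weinstein $X$ [Ga1, CDGG, GPS1].

**(F2)** Let $X$ be a real analytic, stably polarized Weinstein manifold with subanalytic core $\mathfrak c$. Then $\mathcal W(X)^{op}$ is the category of compact objects of $\mu sh_{\mathfrak c}(\mathfrak c)$. The cocore at a smooth point corepresents the microstalk there [GPS2, Theorem 1.4].

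Here $\mu sh_{\mathfrak c}$ is computed from any open contact embedding, compatible with polarizations, of a neighbourhood of $\mathfrak c$ in $X\times T^*\mathbb R^k\times\mathbb R$ into a cosphere bundle. One takes microsheaves supported on $\mathfrak c\times\mathbb R^k\times0$ and restricts to $\mathfrak c$ [NS].

**(F3)** If $X'$ is obtained from $X$ by attaching a flexible Weinstein cobordism, Viterbo restriction $\mathcal W(X')\to\mathcal W(X)$ is an equivalence. Indeed, it is the quotient by the new cocores [GPS1], and cocores of handles attached along loose links vanish [BEE, EL, Mu].

### Microsheaves

Let $\Lambda\subset T^*M$ be closed, conic, subanalytic and isotropic. We use the following standard facts; see [KS, Chapters 4, 6, 7], [NS] and [KL, §2].

**(M1)** $\mu sh_\Lambda$ is a sheaf of presentable stable categories on $\Lambda$. Its global sections are $Sh_\Lambda(M)$, and its restriction functors have both adjoints. Its Hom sheaves are given by $\mu hom$. It is locally invariant under contact transformations.

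**(M2)** For the product with a zero section, $\mu sh_{\Lambda\times\mathbb R^k}$ is the pullback of $\mu sh_\Lambda$. Also, $\mu sh_\Lambda$ agrees with the sheaf attached to $\Lambda\times0\subset T^*M\times\mathbb R\subset S^*(M\times\mathbb R)$.

**(M3)** Let $\Lambda'\subset\Lambda$ be closed, conic and subanalytic. Then $\mu sh_{\Lambda'}\subset\mu sh_\Lambda$ is the full subsheaf of objects whose microstalks vanish at the smooth Lagrangian points of $\Lambda\setminus\Lambda'$.

**(M4)** Let $F,F'$ be constructible with finite-dimensional stalks, and let $i$ be the zero section. Then $i^!\mu hom(F,F')\simeq F^\vee\otimes F'$, where $F^\vee=\mathcal Hom(F,\mathbb Q_M)$. For a conic sheaf on a vector space, the costalk at $0$ is its compactly supported cohomology [KS, Propositions 4.4.2 and 3.7.5].

## 3. Cubical presentations

Let $I_N=\{0<1\}^N$, with least element $\mathbf 0$ and greatest element $\mathbf 1$. Its faces are indexed by words $w\in\{0,1,*\}^N$.

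A *cube* in a stable category $\mathcal E$ is a functor $F:I_N\to\mathcal E$. A face is *acyclic* for $F$ if its total cofibre is zero. For a vertex this says that the object is zero. For an edge it says that the map is invertible.

Let $\mathcal P_N$ be the free stable category on $I_N$. It consists of the finite complexes of the presheaves $h_v$, where $h_v(p)=\mathbb Q$ for $p\le v$ and $h_v(p)=0$ otherwise.

For a set $S$ of faces, let $\mathcal P(N,S)$ be the Verdier quotient of $\mathcal P_N$ by their total cofibres. We do not split-close it, so each of its objects lifts to $\mathcal P_N$. Exact functors $\mathcal P(N,S)\to\mathcal E$ are the cubes in $\mathcal E$ for which every face in $S$ is acyclic.

Let $G(N,S)$ be the free abelian group on the vertices, modulo the alternating sums of the vertices of the faces in $S$.

**Lemma 3.1.** *A cube $F$ is left Kan extended from a full subposet $Q\subset I_N$ if and only if the face $[\mathbf 0,u]$ is acyclic for every $u\notin Q$.*

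*Proof.* The total cofibre of $[\mathbf 0,u]$ is the cofibre of $\operatorname{colim}_{v<u}F(v)\to F(u)$. Suppose $F$ is Kan extended from $Q$ and $u\notin Q$. Then source and target are both the colimit over $\{q\in Q:q<u\}$, so the face is acyclic.

Conversely, suppose these faces are acyclic. The counit $\operatorname{Lan}(F|_Q)\to F$ is invertible on $Q$. It is invertible at every other $u$ by induction on $u$. ∎

**Lemma 3.2.** *Let $E\in\mathcal P_N$. There are a cube $I_{N'}$ containing $I_N$ as a face, and a set $S'$ of its faces, such that:*

1. *$\mathcal P_N\to\mathcal P(N',S')$ is an equivalence;*
2. *a shift of $E$ becomes isomorphic to $h_v$ for a vertex $v$;*
3. *the induced map $G(N',S')\to K_0(\mathcal P_N)$ is an isomorphism.*

*Proof.* There are three ways to extend a cube $F$ canonically to a larger cube. Each extension is characterized by acyclicity of certain faces.

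- (a) Pass to $F\to0$. The conditions are that all new vertices are acyclic.
- (b) Pull back along $I_N\times I_M\to I_N$. The conditions are that all edges in the new directions are acyclic.
- (c) For $Q\subset I_N$, pass to $\operatorname{Lan}(F|_Q)\to F$. By Lemma 3.1, the acyclic faces are $[\mathbf 0,u]\times\{0\}$ for $u\notin Q$ and $\{q\}\times I_1$ for $q\in Q$.

Any sequence of these moves satisfies (1). The new relations in $G$ express each new vertex, inductively, in terms of old ones. Since $K_0(\mathcal P_N)$ is free on the old vertices, (3) holds as well.

It remains to achieve (2). First apply (a), and call the resulting poset $I$. Its terminal vertex now represents zero.

For a finite poset $Q$ and a monotone map $\alpha:Q\to I$, define presheaves on $I$ by
$$Y(Q)=\operatorname*{colim}_{q\in Q}h_{\alpha(q)},\qquad \widetilde Y(Q)=\operatorname{fib}\big(Y(Q)\to h_{\mathbf 1}\big).$$
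The value of $\widetilde Y(Q)$ at $p$ is the reduced rational chain complex of $|Q_p|$, where $Q_p=\{q:\alpha(q)\ge p\}$.

*Claim: some shift of $E$ has the form $\widetilde Y(Q)$.*

Write $E=E_k$, where $E_0=0$ and $E_i=\operatorname{cone}(h_{p_i}[a_i]\to E_{i-1})$. After shifting $E$, we may assume that $d\le a_i\le2d$ for all $i$, for some $d\ge2$. We realize the $E_i$ inductively, keeping every $|Q_p|$ $d$-connected. For $E_0$, take one point mapping to $\mathbf 1$.

Suppose $E_{i-1}=\widetilde Y(Q)$, and put $p=p_i$, $a=a_i$. The attaching map is a class in $\widetilde H_a(|Q_p|;\mathbb Q)$. Since $a\le 2d$, the rational Hurewicz theorem shows that a multiple of this class by a non-zero integer is spherical. Such a rescaling does not change the cone. By simplicial approximation, the rescaled class is represented by a monotone map $g:\Sigma\to Q_p$, where $\Sigma$ is a finite poset with $|\Sigma|\cong S^a$.

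Put $Q'=Q\sqcup\Sigma\sqcup\{c\}$. For $\sigma\in\Sigma$, add the relation $\sigma<c$, and add $\sigma<q$ whenever $g(\sigma)\le q$. Extend $\alpha$ by the constant value $p$; the extension is monotone.

If $p'\le p$, then $|Q'_{p'}|$ is the mapping cone of $|\Sigma|\to|Q_{p'}|$. Otherwise $Q'_{p'}=Q_{p'}$. So connectivity is preserved. Moreover $Y(Q')$ is the pushout of
$$Y(Q)\leftarrow h_p\otimes C_*(|\Sigma|)\to h_p .$$
Hence $\widetilde Y(Q')\simeq E_i$, which proves the claim.

Choose an order embedding $j:Q\to I_M$, for example by sending each element to its down-set. Apply (b), and embed $Q$ in $I\times I_M$ by $(\alpha,j)$. Then apply (c) to this copy of $Q$. The value of the Kan extension at the terminal vertex is $Y(Q)$. Because $h_{\mathbf 1}$ represents zero, this is $\widetilde Y(Q)$, a shift of $E$. ∎

For any set $S$ of faces of $I_N$, the lemma gives $\mathcal P(N',S\cup S')\simeq\mathcal P(N,S)$ and $G(N',S\cup S')\cong G(N,S)$. Thus, in any cubical presentation, **any object can be made a vertex up to shift**, while all old vertices are kept. Adding that vertex to $S$ then presents the quotient by the object.

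**Proposition 3.3.** *Let $B$ be finite cell and let $E_1,\dots,E_r\in\operatorname{Fin}B$. There is an equivalence $\operatorname{Fin}B\simeq\mathcal P(N,S)$ under which each $E_i$ is a shift of a vertex. If $K_0(\operatorname{Fin}B)=0$, we can also arrange that $G(N,S)=0$.*

*Proof.* We induct on the number of generators, starting from $\operatorname{Fin}\mathbb Q=\mathcal P(0,\varnothing)$.

Let $B'=B\langle x\rangle$ with $dx=g$. View $g$ as a map $U\to B$, where $U$ is a shift of $B$. An exact functor out of $\operatorname{Fin}B'$ is an exact functor out of $\operatorname{Fin}B$ together with a nullhomotopy of the image of $g$. Such a nullhomotopy is the same as a section of $\operatorname{fib}(g)\to U$. So $\operatorname{Fin}B'$ is obtained in two steps:

- freely adjoin an object $U'$ and a map $U'\to\operatorname{fib}(g)$;
- take the quotient by the cone of the composite $U'\to U$.

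We have already seen that the second step preserves cubical presentability. For the first, make a shift of $\operatorname{fib}(g)$ into a vertex $v$. Consider $(N+1)$-cubes $F'\to F$, where $F$ satisfies the old conditions and $F'$ is left Kan extended from $\{v\}$. By Lemma 3.1 these are face conditions. By adjunction, such a cube is the same as $F$ together with an object mapping to $F(v)$. This completes the induction.

Now make the $E_i$ into vertices.

Finally, suppose $K_0(\operatorname{Fin}B)=0$. Let $\mathcal D$ be the kernel of $\mathcal P_N\to\mathcal P(N,S)$. The sequence
$$K_0(\mathcal D)\to K_0(\mathcal P_N)\to K_0(\mathcal P(N,S))\to0$$
is exact. So for each vertex $v$ there is $D_v\in\mathcal D$ with $[D_v]=[h_v]$. Use Lemma 3.2 to make the $D_v$ into vertices, and add these vertices to $S$. The category does not change, since the $D_v$ were already zero in it. By Lemma 3.2(3), the group $G$ becomes zero. ∎

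## 4. Subdomains of the Fermat quartic

### 4.1. The core

Put $f=\sum_{j=0}^n z_j^4$ and $V=f^{-1}(1)$. Equip $V$ with the restriction $\lambda$ of $\frac12\sum(x_jdy_j-y_jdx_j)$. Consider Pham's join [Ph]
$$J=\{z\in V: z_j^4\ge0\text{ for all }j\}.$$
It is the join of $n+1$ four-point sets. Its open simplices are its intersections with the *orthants*, by which we mean products of open real or imaginary half-axes and copies of $\{0\}$.

**Lemma 4.1.** *$V$ is Weinstein with Morse function $\phi=\sum|z_j|^2$. The critical points are the barycentres of the simplices of $J$, and the stable manifolds are the open simplices. A critical point of index $r-1$ has critical value $\sqrt r$.*

*Proof.* The Liouville field $\zeta=\frac14\nabla\phi$ is the orthogonal projection of $z/2$ to $TV$. It is therefore complete, and
$$\zeta_j=\frac12\Big(z_j-\frac{\bar z_j^{\,3}}{\sum_l|z_l|^6}\Big).$$
At a zero of $\zeta$, all $z_j^4$ are non-negative and all non-zero $|z_j|$ are equal. So the zeros are the barycentres. If $r$ coordinates are non-zero, then $\phi=\sqrt r$.

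By symmetry, assume these coordinates are $z_0=\dots=z_{r-1}=r^{-1/4}$. The tangent space is $\{\sum_{j<r}v_j=0\}$. On it, the linearization of $\zeta$ is
$$v_j\mapsto\tfrac12(v_j-3\bar v_j)\quad(j<r),\qquad v_j\mapsto\tfrac12v_j\quad(j\ge r).$$
This is nondegenerate, and its negative eigenspace is the tangent space of the simplex.

The formula for $\zeta$ shows that every open simplex is invariant. So each stable manifold is contained in the corresponding open simplex. Since $J$ is compact and invariant, each of its points lies in some stable manifold. Hence the inclusions are equalities. ∎

All handles of index $n$ are attached at the same, highest, level. We may therefore omit any set $\mathcal T$ of them. The completion of the resulting Weinstein subdomain is
$$X_{\mathcal T}=V\setminus\bigcup_{\tau\in\mathcal T}(\text{cocore of }\tau).$$
It is real analytic. Its core $\mathfrak c$ is the semialgebraic set obtained from $J$ by removing the open top simplices in $\mathcal T$.

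Identify $\mathbb C^{n+1}$ symplectically with $T^*\mathbb R^{n+1}$. This gives a stable polarization of $X_{\mathcal T}$. The cone $\mathbb L=\mathbb R_{\ge0}\cdot\mathfrak c$ is a union of orthants, so it is conic for the cotangent scaling as well.

**Lemma 4.2.** *There is an equivalence $\mu sh_{\mathfrak c}(\mathfrak c)\simeq\mu sh_{\mathbb L}(\mathbb L\setminus\{0\})$ which preserves microstalks up to shift. Here $0$ is the origin of $\mathbb C^{n+1}$.*

*Proof.* Let $V^0\subset V$ be a large sublevel set of $\phi$, and let $\Delta$ be a small open interval around $0$. The field $\nabla\operatorname{Re}f=(4\bar z_j^{\,3})_j$ is, up to sign, the Hamiltonian field of $\operatorname{Im}f$. Its flow gives an embedding $V^0\times\Delta\to\mathbb C^{n+1}$ which pulls the symplectic form back to $d\lambda$.

By the coisotropic neighbourhood theorem, this extends to a symplectic embedding $\psi$ of a neighbourhood in $V^0\times T^*\Delta$. The field $\nabla\operatorname{Re}f$ is tangent to every orthant. So $\psi$ identifies $\mathfrak c\times\Delta$ with a neighbourhood of $\mathfrak c$ in $\mathbb L$.

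The product Liouville form and the pullback of the tautological form differ by a closed form. Both vanish along the strata of the deformation retract $J\times\Delta$. Their difference therefore has a primitive vanishing on $J\times\Delta$. Hence $\psi$ lifts to a contact embedding of contactizations which takes $\mathfrak c\times\Delta\times0$ to $\mathbb L\times0$. By (F2) and (M2), $\mu sh_{\mathfrak c}=\mu sh_{\mathbb L}|_{\mathfrak c}$.

It remains to see that $\mu sh_{\mathbb L}$ is locally constant along each orthant. Multiplying coordinates by fourth roots of unity moves the orthant into the zero section. This linear symplectomorphism lifts to a contact transformation which preserves the zero lift of the union of all orthants. Near an orthant in the zero section, the support is the product of that orthant with a conic isotropic set, so (M1) and (M2) give local constancy.

Thus sections over $\mathbb L\setminus\{0\}\cong\mathfrak c\times\mathbb R_{>0}$ are the same as sections over $\mathfrak c$. ∎

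### 4.2. Microsheaves on a product of tripods

Let $\Lambda_1\subset T^*\mathbb R$ be the union of the zero section and the positive cotangent ray at $0$. A sheaf in $Sh_{\Lambda_1}(\mathbb R)$ is the same as a map $F(0)\to F(1)$, from its stalk on $\mathbb R_{>0}$ to its stalk on $\mathbb R_{<0}$. Label these two legs $0$ and $1$, and label the cotangent ray $*$. The microstalk on the leg $*$ is a shift of the cone of the map.

Put $\Lambda_N=(\Lambda_1)^N$. By the Künneth formula for sheaves [KL, Theorem 1.2],
$$\mathcal A:=Sh_{\Lambda_N}(\mathbb R^N)=\operatorname{Fun}(I_N,\mathbb Q\text{-Mod})=A\text{-Mod},$$
where $A$ is the incidence algebra of $I_N$. This algebra is smooth and finite-dimensional. The microstalk on the top orthant $w\in\{0,1,*\}^N$ is a shift of the total cofibre of the face $w$.

Let $\mathcal C=\mu sh_{\Lambda_N}(\Lambda_N\setminus\{0\})$. Let $\rho:\mathcal A\to\mathcal C$ be restriction, with left adjoint $\ell$. The cofibre of the counit $\ell\rho\to\mathrm{id}$ preserves colimits. So it is given by an $A$-bimodule $\Theta$, and
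$$\operatorname{Hom}(\Theta\otimes_AF,F')=\operatorname{fib}\big(\operatorname{Hom}(F,F')\to\operatorname{Hom}(\rho F,\rho F')\big).\tag{1}$$

The next lemma is an instance of the relation between microlocalization and Serre duality studied by Kuo and Li; see [KL, §1].

**Lemma 4.3.** $\Theta\simeq A^![N]$.

*Proof.* Let $F,F'$ be finite-dimensional. By (M1), the right side of (1) is the costalk of $\mu hom(F,F')$ at the origin. The sheaf $F^\vee\otimes F'$ is conic on $\mathbb R^N$. So by (M4) and Verdier duality, this costalk is
$$\Gamma_c(\mathbb R^N,F^\vee\otimes F')\simeq\operatorname{Hom}(F',F)^*[-N].$$
On the other hand, smoothness of $A$ gives
$$\operatorname{Hom}(A^!\otimes_AF,F')\simeq A\otimes_{A^e}\operatorname{Hom}_{\mathbb Q}(F,F')\simeq F^*\otimes_AF'\simeq\operatorname{Hom}(F',F)^*.$$
These identifications are natural in $F$ and $F'$. Taking $F=A$ and $F'=A^*$ gives an isomorphism of bimodules $\Theta^*\simeq(A^![N])^*$. The right side has finite-dimensional cohomology, so we may dualize again. ∎

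Let $m\ge2$ and $n=N+m$. Put $\mathbb L_0=\Lambda_N\times\mathbb R^{m+1}\subset T^*\mathbb R^{n+1}$. Its top orthants are the pairs $(w,s)$ with $s\in\{\pm\}^{m+1}$. The principle that suspension produces Calabi–Yau completions appears in [Se, LU]. Here it takes the following form.

**Lemma 4.4.** *The category $\mathcal M=\mu sh_{\mathbb L_0}(\mathbb L_0\setminus\{0\})$ is equivalent to the category of pairs*
$$\big(F\in\mathcal A,\ \ A^![n-1]\otimes_AF\to F\big).$$
*The microstalk at $(w,s)$ is a shift of the total cofibre of the face $w$ of $F$.*

*Proof.* Cover $\mathbb L_0\setminus\{0\}$ by the open sets $\Lambda_N\times(\mathbb R^{m+1}\setminus\{0\})$ and $(\Lambda_N\setminus\{0\})\times\mathbb R^{m+1}$. By (M2) and the sheaf property,
$$\mathcal M=\operatorname{Fun}(S^m,\mathcal A)\times_{\operatorname{Fun}(S^m,\mathcal C)}\mathcal C,$$
where $S^m$ is regarded as a homotopy type. Evaluation at a base point gives a functor $\mathcal M\to\mathcal A$.

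Let $u:\mathcal E\to\mathcal A$ be any functor from a small $\infty$-category. The space of lifts of $u$ to $\mathcal M$ is the fibre of
$$\Omega^m\big(\operatorname{Fun}(\mathcal E,\mathcal A)^\simeq,u\big)\to\Omega^m\big(\operatorname{Fun}(\mathcal E,\mathcal C)^\simeq,\rho u\big).$$
Automorphisms form a union of components of the space of endomorphisms. Since $m\ge2$, the map above is therefore
$$\Omega^{m-1}\big(\operatorname{Map}(u,u),\mathrm{id}\big)\to\Omega^{m-1}\big(\operatorname{Map}(\rho u,\rho u),\mathrm{id}\big).$$
Subtracting the identity moves both base points to zero. This is compatible with the exact functor $\rho$ and natural in $(\mathcal E,u)$. By the definition of $\Theta$, the fibre is then
$$\operatorname{Map}(\Theta[m-1]\otimes_Au,\,u).$$

By Lemma 4.3, $\Theta[m-1]=A^![n-1]$. So this is also the space of lifts of $u$ to the category of pairs. The Yoneda lemma gives an equivalence over $\mathcal A$.

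The microstalk at $(w,s)$ is evaluation at a point of $S^m$ followed by the microstalk at $w$. Since $S^m$ is connected, we may use the base point. ∎

### 4.3. Proof of Theorem D

Choose $\operatorname{Fin}B\simeq\mathcal P(N,S)$ as in Proposition 3.3, and take any $n\ge N+2$. Define $X=X_{\mathcal T}$ by keeping exactly the top simplices $(w,s)$ of $J\cap\mathbb L_0$ with $w\notin S$.

By Lemmas 4.2 and 4.4 and by (M3), $\mu sh_{\mathfrak c}(\mathfrak c)$ is the category of pairs $(F,\ A^![n-1]\otimes_AF\to F)$ for which every face in $S$ is acyclic.

Let $B_0$ be the endomorphism algebra of $\bigoplus_vh_v$ in $\mathcal P(N,S)$. It is Morita equivalent to $B$. The cubes $F$ above form the image of the fully faithful restriction functor $B_0\text{-Mod}\to A\text{-Mod}$.

Full faithfulness means that $B_0\otimes_AB_0\simeq B_0$. In other words, the perfect $A^e$-module $A$ becomes $B_0$ after base change to $B_0^e$. Taking duals gives
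$$B_0\otimes_AA^!\otimes_AB_0\simeq B_0^!$$
(compare [Ke]). So, for a $B_0$-module $F$, a map of $A$-modules $A^![n-1]\otimes_AF\to F$ is the same as a map of $B_0$-modules $B_0^![n-1]\otimes_{B_0}F\to F$.

The inverse dualizing functor is Morita invariant. Hence
$$\mu sh_{\mathfrak c}(\mathfrak c)\simeq\Pi_n(B)\text{-Mod},$$
compatibly with the forgetful functors to $B\text{-Mod}$. By (F2) and the duality between perfect left and right modules, $\mathcal W(X)\simeq\operatorname{Perf}\Pi_n(B)$.

Suppose $E_i$ is a shift of the vertex $v$. We may assume $v\notin S$, duplicating $v$ by move (b) if necessary. Up to shift, the microstalk at $(v,s)$ is the functor $F\mapsto E_i\otimes_BF$. So the corresponding cocore, suitably graded, is $E_i\otimes_B\Pi_n(B)$. ∎

### 4.4. Making the manifold Euclidean

**Proposition 4.5.** *Suppose that $K_0(\operatorname{Fin}B)=0$. Then the equivalence and the statement about cocores in Theorem D also hold for a Weinstein manifold diffeomorphic to $\mathbb R^{2n}$.*

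*Proof.* Arrange that $G(N,S)=0$, take $n\ge4$, and construct $X$ as above. The core contains the $(n-1)$-skeleton of the $(n-1)$-connected complex $J$. So $X$ is $(n-2)$-connected.

Orient the simplices by the order of the coordinates. Then $H^n(X;\mathbb Z)$ is generated by the $(w,s)$, subject to the following relations:

- $(w,s)=0$ for $w\in S$;
- $(w,s)+(w,s')=0$ when $s$ and $s'$ differ in one place;
- $(w_0,s)+(w_1,s)+(w_*,s)=0$ when the three words differ only in one place, where they read $0$, $1$, $*$.

Fix $s$ and put $[w]=(-1)^{e(w)}(w,s)$, where $e(w)$ is the number of letters $1$ in $w$. The last relation becomes $[w_*]=[w_1]-[w_0]$. Hence $H^n(X;\mathbb Z)\cong G(N,S)=0$. It follows that $H_n(X;\mathbb Z)=0$ and that $H_{n-1}(X;\mathbb Z)$ is free.

Let $X^0\subset V^0$ be the corresponding Weinstein domains. The cobordism between them has only $n$-handles. The boundary map $H_n(V^0,X^0)\to H_{n-1}(X^0)$ is onto, since $H_{n-1}(V^0)=0$. After smooth handle slides, a subset of the handles therefore maps to a basis of $H_{n-1}(X^0)$. Let $W$ be the cobordism formed by these handles.

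Then $X^0\cup W$ is contractible. Its boundary is simply connected, because all handles have index at most $n$. By the h-cobordism theorem it is a ball.

The cobordism $W$ inherits a nondegenerate 2-form from $V^0$. By [CE, Theorem 13.1], it carries a flexible Weinstein structure extending the given structure near $\partial X^0$. Let $X'$ be the completion of $X^0\cup W$. By (F3), $\mathcal W(X')\simeq\mathcal W(X)$. There is no ambiguity in gradings or background classes, since both manifolds are 2-connected.

By general position, the new attaching spheres miss the boundaries of the old cocores. So the old cocores extend to cocores of $X'$, which Viterbo restriction sends back to the old ones. ∎

## 5. An Inoue-type algebra

Put $K=\mathbb Q(\sqrt2)$ and $O=\mathbb Z[\sqrt2]$, and write $a\mapsto\bar a$ for Galois conjugation. Let $\varepsilon=3+2\sqrt2$, so that $\bar\varepsilon=\varepsilon^{-1}$.

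Define automorphisms of the $\mathbb Q$-algebra $R=K[x,y,z]$ as follows. Each fixes those of $\sqrt2,x,y,z$ which are not listed.
$$\begin{aligned}
\tau_a&:\ x\mapsto x+a\qquad(a\in O),\\
t&:\ x\mapsto\varepsilon x,\quad y\mapsto y+\sqrt2,\\
c&:\ \sqrt2\mapsto-\sqrt2,\quad z\mapsto z+1.
\end{aligned}$$
They satisfy
$$t\tau_at^{-1}=\tau_{a/\varepsilon},\qquad c\tau_ac^{-1}=\tau_{\bar a},\qquad ctc^{-1}=t^{-1}.$$
So they define an action of $\Gamma=(O\rtimes\langle t\rangle)\rtimes\langle c\rangle$. Set
$$Z=R\rtimes\Gamma .$$

The group $\Gamma$ is the fundamental group of a $T^2$-bundle over the Klein bottle. The element $t$ preserves the orientations of both fibre and base, and $c$ reverses both. So this aspherical 4-manifold is orientable. Poincaré duality gives
$$C_*(\Gamma;-)\simeq C^*(\Gamma;-)[4].\tag{2}$$

Let $\omega=\Omega^3_{R/\mathbb Q}$, an equivariant line bundle. Its generator $e=dx\wedge dy\wedge dz$ is fixed by $O$ and by $c$, and $t(e)=\varepsilon e$.

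**Lemma 5.1.** *We have $H^*(\Gamma;R)=\mathbb Q$ and $H^*(\Gamma;\omega)=\mathbb Q[-1]$. For every other integer $j$, $H^*(\Gamma;\omega^j)=0$.*

*Proof.* We take cohomology successively for $O$, $\langle t\rangle$ and $\langle c\rangle$. We use one fact repeatedly. Let $T$ be a non-trivial translation acting on polynomials in one variable in characteristic zero. Then $T-1$ is onto, with kernel the constants. For a scalar $\mu\ne1$, the operator $\mu T-1$ is bijective.

Applying this to $\tau_1$ gives
$$H^*(O;K[x])=H^*(O/\mathbb Z;K)=K\oplus K[-1].$$
In particular $H^1$ is a quotient of $\operatorname{Hom}(O,K)$. That space is spanned by the inclusion and by $\theta:a\mapsto\bar a$. The inclusion is the coboundary of $x$, so $\theta$ spans $H^1$. Since $t^{-1}\tau_at=\tau_{\varepsilon a}$, we have $t\theta=\varepsilon^{-1}\theta$. Also $c\theta=\theta$. Therefore
$$H^0(O;\omega^j)=K[y,z]\,e^j,\qquad H^1(O;\omega^j)=K[y,z]\,\theta e^j .$$

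The element $t$ acts on these by translation in $y$, multiplied by $\varepsilon^j$ and $\varepsilon^{j-1}$ respectively. Since $\varepsilon$ has infinite order, the cohomology of $O\rtimes\langle t\rangle$ vanishes unless $j\in\{0,1\}$. In those two cases it is a copy of $K[z]$ in degree $j$.

Finally, $K[z]=\mathbb Q[z]\oplus\sqrt2\,\mathbb Q[z]$. The element $c$ acts by translation on the first summand and by minus translation on the second. This leaves one copy of $\mathbb Q$. ∎

Left or right $Z$-modules are $\Gamma$-equivariant $R$-modules. An equivariant line bundle $P$ gives a $Z$-bimodule $P\rtimes\Gamma=\bigoplus_\gamma P\gamma$. Tensoring with this bimodule over $Z$ is tensoring with $P$ over $R$.

Let $\mathcal O=\mathbb Q\otimes_{\mathbb Q\Gamma}Z$ be the equivariant module $R$. A finite free resolution of $\mathbb Q$ over $\mathbb Q\Gamma$ shows that $\mathcal O$ is perfect. Its class in $K_0$ is $\chi(\Gamma)[Z]=0$.

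**Proposition 5.2.** *Put $H=H^*(T^2;\mathbb Q)$, and take tensor powers over $Z$. Then*
$$HH\big(Z,(Z^!)^{\otimes j}\big)\simeq\begin{cases}H[6]^{\oplus2}&j=0,\\ H&j=1,\\ 0&j\ge2,\end{cases}$$
*and*
$$\operatorname{Hom}_Z\big(\mathcal O,\mathcal O\otimes_Z(Z^!)^{\otimes j}\big)\simeq\begin{cases}\mathbb Q&j=0,\\ 0&j\ge1.\end{cases}$$

*Proof.* Identify $Z^e$ with $(R\otimes R)\rtimes(\Gamma\times\Gamma)$. The bimodule $Z$ is induced from the module $R$ over the subalgebra $(R\otimes R)\rtimes\Gamma$, where $\Gamma$ is embedded diagonally.

Since $R$ is smooth of dimension 3, we have $\operatorname{Hom}_{R\otimes R}(R,R\otimes R)=\omega^{-1}[-3]$ equivariantly. Using (2),
$$Z^!=C^*\big(\Gamma;\ \omega^{-1}[-3]\otimes\mathbb Q[\Gamma\times\Gamma]\big)=(\omega^{-1}\rtimes\Gamma)[-7].$$
Hence $(Z^!)^{\otimes j}=(\omega^{-j}\rtimes\Gamma)[-7j]$. The Hom complex in the statement is then $C^*(\Gamma;\omega^{-j})[-7j]$, which Lemma 5.1 computes.

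The same description of $Z$ as an induced bimodule gives
$$HH(Z,P\rtimes\Gamma)=C_*\Big(\Gamma;\ \bigoplus_\gamma HH(R,P\gamma)\Big).$$
Let $\gamma=\tau_at^ic^l\ne1$. Then $\gamma(r)-r$ is a unit for some $r\in R$. Take $r=z$ if $l\ne0$, take $r=y$ if $l=0$ and $i\ne0$, and take $r=x$ otherwise. The element $r\otimes1-1\otimes r$ acts by zero on $R$ and invertibly on $P\gamma$. So $HH(R,P\gamma)=0$.

For $\gamma=1$, the Hochschild–Kostant–Rosenberg map is an equivariant quasi-isomorphism
$$HH(R,P)\simeq\bigoplus_qP\otimes_R\Omega^q_R[q].$$
The forms $dy$ and $dz$ are invariant, and $R\,dx\cong\omega$ equivariantly. Thus $\bigoplus_q\Omega_R^q[q]\cong(R\oplus\omega[1])\otimes H[2]$. Applying (2) again,
$$HH\big(Z,(Z^!)^{\otimes j}\big)\simeq\Big(C^*(\Gamma;\omega^{-j})\oplus C^*(\Gamma;\omega^{1-j})[1]\Big)\otimes H[6-7j].$$
Lemma 5.1 gives the result. ∎

To apply Theorem D we need finite cell models. The next lemma is Mather's mapping torus trick [Ma]. For a general finiteness criterion, see [Ef].

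**Lemma 5.3.** *If $B$ is of finite type and $g$ is an automorphism of $B$, then $B\rtimes_g\mathbb Z$ is finite cell.*

*Proof.* Let $h$ be an endomorphism of a dg algebra $D$. Let $T(D,h)$ be the tensor algebra over $D$ of the graph bimodule of $h$, with its generator $s$ inverted in the derived sense. An action of $T(D,h)$ on an object $M$ of a stable category is a $D$-action together with an isomorphism $h^*M\simeq M$. In particular $T(B,g)=B\rtimes_g\mathbb Z$.

If $D$ is finite cell, so is $T(D,h)$. Indeed, the graph bimodule has a semifree resolution generated by $s$ and one further element for each generator of $D$. Inverting $s$ takes four more generators: a left inverse, a right inverse and two homotopies.

For maps $i:B\to D$ and $j:D\to B$, we have $T(B,ji)\simeq T(D,ij)$. Both algebras classify, in any stable category, a $B$-module $M$ and a $D$-module $M'$ together with isomorphisms $j^*M\simeq M'$ and $i^*M'\simeq M$. The first isomorphism identifies the underlying objects, so the Yoneda lemma gives an equivalence of algebras.

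Now choose a finite cell $D$ and maps $i:B\to D$, $p:D\to B$ with $pi\simeq\mathrm{id}$. Then $T(B,g)\simeq T(B,gpi)\simeq T(D,igp)$, which is finite cell. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Put $B_1=Z\otimes C$ and
$$B=B_1\otimes\operatorname{End}(\mathbb Q\oplus\mathbb Q[1]).$$
The algebra $R\otimes C\otimes\operatorname{End}(\mathbb Q\oplus\mathbb Q[1])$ is of finite type by (A1). The algebra $B$ is obtained from it by four successive crossed products with $\mathbb Z$. So $B$ is finite cell by Lemma 5.3.

Under the Morita equivalence $\operatorname{Perf}B\simeq\operatorname{Perf}B_1$, the free module corresponds to $B_1\oplus B_1[1]$, whose class is zero. By (A2), $K_0(\operatorname{Fin}B)=0$, and $\operatorname{Fin}B$ consists of all objects of class zero. In particular it contains each $\mathcal O\otimes E_i$.

Theorem D and Proposition 4.5 now give, for every large $n$, a Weinstein manifold $X$ diffeomorphic to $\mathbb R^{2n}$ with
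$$\mathcal W(X)\simeq\operatorname{Perf}\Pi,\qquad\Pi=T_{B_1}(M),\qquad M=(Z^!\otimes C^!)[n-1].$$
The functor $\Phi(E)=(\mathcal O\otimes E)\otimes_{B_1}\Pi$ sends each $E_i$ to a graded cocore.

*Full faithfulness.* For $E,E'\in\operatorname{Perf}C$, adjunction and the Künneth formula identify $\operatorname{Hom}_\Pi(\Phi E,\Phi E')$ with
$$\bigoplus_{j\ge0}\operatorname{Hom}_Z\big(\mathcal O,\mathcal O\otimes_Z(Z^!)^{\otimes j}\big)\otimes\operatorname{Hom}_C\big(E,E'\otimes_C(C^!)^{\otimes j}\big)[j(n-1)].$$
By Proposition 5.2 only the term $j=0$ survives, and it is $\operatorname{Hom}_C(E,E')$.

*Symplectic cohomology.* A tensor algebra has the standard triangle of bimodules
$$\Pi\otimes_{B_1}M\otimes_{B_1}\Pi\to\Pi\otimes_{B_1}\Pi\to\Pi.$$
Applying $\Pi\otimes_{\Pi^e}-$ and splitting by tensor length gives
$$HH(\Pi)\simeq HH(B_1)\oplus\bigoplus_{j\ge1}\operatorname{cone}\Big(1-\sigma_j:\ HH(B_1,M^{\otimes j})\to HH(B_1,M^{\otimes j})\Big).$$
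Here $\sigma_j$ is cyclic rotation of the $j$ factors, so $\sigma_1=\mathrm{id}$. By the Künneth formula,
$$HH(B_1,M^{\otimes j})=HH\big(Z,(Z^!)^{\otimes j}\big)\otimes HH\big(C,(C^!)^{\otimes j}\big)[j(n-1)].$$
By Proposition 5.2 this vanishes for $j\ge2$. The remaining terms give
$$HH(\Pi)\simeq\big(H\otimes HH(C)\big)^{\oplus2}[6]\ \oplus\ H\otimes HH^*(C)\otimes\big(\mathbb Q[n]\oplus\mathbb Q[n-1]\big).$$
By (F1), $SH^*(X)$ is the cohomology of $HH(\Pi)[-n]$. This is the stated formula. ∎

**Proof of Theorem A.** Take $C=E_1=\mathbb Q$ in Theorem B, and extend scalars from $\mathbb Q$ to $\mathbb K$. ∎

**Proof of Corollary C.** Theorem B gives (1)⇒(3), and (3)⇒(2) is immediate.

The implication (2)⇒(1) is the known fact that $\mathcal W(X)$ is of finite type. After deformation, $X$ admits a Lefschetz fibration [GP]. By [GPS1], the associated partially wrapped category is generated by an exceptional collection of thimbles, so it is smooth and proper. Also by [GPS1], $\mathcal W(X)$ is its split-closed quotient by finitely many linking disks. Such a quotient adjoins finitely many contracting homotopies, so it is of finite type.

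For the last statement, let $D$ be a finite-dimensional algebra. By Auslander's theorem [Au], $D=eCe$ for an idempotent $e$ in a finite-dimensional algebra $C$ of finite global dimension. Since $\mathbb Q$ is perfect, $C$ is smooth, and hence of finite type. The projective module $eC$ has derived endomorphism algebra $D$. ∎
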